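# A geometric classification of the elementary amenable subgroups of Thompson's group F

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bleak proved that a group of piecewise-linear homeomorphisms of the interval has derived length $m$ exactly when it has depth $m$. We extend this equality to all ordinals. For subgroups of the Thompson groups $F_n$, we then prove that the depth is an ordinal exactly when the group is balanced. It follows that every subgroup of $F$ is either elementary amenable or contains a copy of $F$. This is the Brin–Sapir conjecture for $F$.

## 1. Introduction

Let $\mathrm{PL}$ be the group of orientation-preserving piecewise-linear homeomorphisms of $[0,1]$ with finitely many breakpoints. Groups act on the right, $g^h=h^{-1}gh$, and $H'$ is the commutator subgroup of $H$.

An *orbital* of $H\le \mathrm{PL}$ is a component of the set of points moved by $H$. An element preserving $A=(a,b)$ *realizes* the end $a$ if it is not the identity on any interval $(a,a+\varepsilon)$, and similarly for $b$. Following [1], $G$ is *balanced* if, for every $H\le G$ and every orbital $A$ of $H$, each element of $H$ that realizes one end of $A$ realizes both.

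### Previous results

Bleak [1] proved that $G\le\mathrm{PL}$ has derived length $m$ if and only if the longest strictly nested chain of orbitals of elements of $G$ has $m$ members. He also found a non-solvable group that embeds in every non-solvable subgroup of $\mathrm{PL}$ [2]. Bleak, Brough and Hermiller [4] showed that a finitely generated subgroup is non-solvable exactly when it admits a transition chain, and exactly when it contains the Brin–Navas group.

Beyond the solvable groups, Brin's Ubiquity Theorem [5] says that a subgroup of $\mathrm{PL}$ which is not balanced contains a copy of $F$. The group $F$ is not elementary amenable [7]. Extending work of Brin [6], Bleak, Brin and Moore [3] constructed finitely generated elementary amenable subgroups of $F$ of class $\alpha+2$ for every $\alpha<\varepsilon_0$.

Brin and Sapir conjectured that containing $F$ is the only obstruction to elementary amenability; see [6], [12, Problem 6.2] and [3, Conjecture 1]. To our knowledge this has remained open, even for subgroups of $F$.

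### New results

A *pair* of $G$ is $(H,A)$, where $H\le G$ is finitely generated and $A$ is an orbital of $H$. Write $(L,B)\prec(H,A)$ if $L\le H$, $B\subset A$, and no element of $L$ realizes an end of $A$. Put
$$\rho(H,A)=\sup\{\rho(L,B)+1:(L,B)\prec(H,A)\},\qquad \operatorname{dp}(G)=\sup_{(H,A)}\bigl(\rho(H,A)+1\bigr).$$
Here $\rho(H,A)=\infty$ if $(H,A)$ starts an infinite descending chain. We regard $\infty=\infty+1$ as larger than every ordinal. Call $\operatorname{dp}(G)$ the *ordinal depth* of $G$.

Define the *ordinal derived length* $\lambda(G)$ recursively: $\lambda(G)\le\alpha$ if $\lambda(H')<\alpha$ for every nontrivial finitely generated $H\le G$. Put $\lambda(G)=\infty$ if this holds for no ordinal $\alpha$. For finite $m$, induction shows that $\lambda(G)=m$ exactly when $G$ has derived length $m$.

For an integer $n\ge2$, let $P_n\le\mathrm{PL}$ consist of the maps with slopes in $n^{\mathbb Z}$ and rational breakpoints. It contains the Thompson group $F_n$, where $F_2=F$.

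**Theorem A.** *For every subgroup $G\le P_n$, the following are equivalent.*

1. *$G$ is balanced.*
2. *$\operatorname{dp}(G)<\infty$.*
3. *$G$ is elementary amenable.*
4. *$G$ has no subgroup isomorphic to $F$.*

**Theorem B.** *For every $G\le\mathrm{PL}$, we have $\operatorname{dp}(G)=\lambda(G)$.*

In particular, ordinal depth agrees with Bleak's depth whenever either is finite. Theorem B continues his classification through the ordinals, and Theorem A determines which subgroups of $F_n$ it reaches.

**Corollary C.**

1. *Every amenable subgroup of $P_n$, and in particular of $F$, is elementary amenable.*
2. *Every subgroup of Thompson's group $T$ is elementary amenable, contains $F$, or contains a non-abelian free group.*

Only Corollary C(1) uses the recent theorem that $F$ is non-amenable [9, 11].

The conjecture is stated in [3] for all subgroups of $\mathrm{PL}$, and we do not prove it in that generality. Sections 2 and 3 apply to all of $\mathrm{PL}$, but Section 4 uses the arithmetic of $P_n$.

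The main implication of Theorem A is (1)⇒(2). Section 3 shows that a counterexample would give an infinite sequence of graphs of germs, each covering the previous one. Section 4 uses the tree-like geometry of these graphs to rule out such a sequence.

## 2. Ordinal depth

We use the following elementary facts throughout. Let $A$ be an orbital of $H\le\mathrm{PL}$.

- Every $H$-orbit in $A$ accumulates at both ends of $A$.
- No element of $H'$ realizes an end of $A$, because the slope at an end is multiplicative.
- If $H$ is finitely generated, it has finitely many orbitals and embeds in the product of its restrictions to them. Each end of $A$ is realized by some generator.

Call a group *tame* if $\lambda<\infty$, and *wild* otherwise.

**Lemma 2.1.** *Tame groups are elementary amenable. Tameness passes to subgroups, quotients and finite direct products. A group is tame if its commutator subgroup is tame, or if all its finitely generated subgroups are tame.*

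*Proof.* The first assertion follows by induction on $\lambda$, since $G$ is the directed union of its finitely generated subgroups $H$, and $H/H'$ is abelian.

The condition $\lambda\le\alpha$ clearly passes to subgroups. By induction on $\alpha$ it passes to quotients and finite products: finitely generated subgroups of a quotient lift to finitely generated subgroups, and $H'\le H_1'\times H_2'$ if $H$ has projections $H_1,H_2$.

Finally, $\lambda(G)\le\lambda(G')+1$, and $\lambda(G)$ is the supremum of $\lambda(H)$ over finitely generated $H\le G$. ∎

**Proof of Theorem B.** By induction, $\rho(H,A)$ depends only on the restricted group $H|_A$. We claim that for nontrivial finitely generated $H$,
$$\max_A\rho(H,A)=\operatorname{dp}(H'),$$
where $A$ runs over the orbitals of $H$. Every pair of $H'$ lies below some $(H,A)$, which gives the inequality $\ge$.

For the converse we use the displacement argument of [1]. Let $(L,B)\prec(H,A)$. The support of $L$ in $A$ lies in a compact interval $J\subset A$. Choose $h\in H$ with $Jh\cap J=\emptyset$. As $l$ runs over a finite generating set of $L$, the elements $l(l^h)^{-1}$ generate a subgroup $L^*\le H'$ with $L^*|_B=L|_B$. Hence
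$$\rho(L,B)+1=\rho(L^*,B)+1\le\operatorname{dp}(H'),$$
which proves the claim.

Thus $\operatorname{dp}(G)\le\alpha$ if and only if $\operatorname{dp}(H')<\alpha$ for all nontrivial finitely generated $H\le G$. This is the recursion defining $\lambda$, so the theorem follows by induction on $\alpha$. ∎

## 3. A balanced wild group has nested germs

**Proposition 3.1.** *Let $G\le\mathrm{PL}$ be finitely generated, balanced and wild. There are points $a_0\le a_1\le\cdots$ in $[0,1)$ and finitely generated subgroups $H_0\ge H_1\ge\cdots$ of $G$ such that the groups*
$$K_k=\{g\in G: g\text{ is the identity on }[a_k,a_k+\varepsilon)\text{ for some }\varepsilon>0\}$$
*satisfy, for all $k$,*
$$K_{k+1}\le K_k,\qquad H_{k+1}\le K_k,\qquad H_k\not\le K_k. \tag{$*$}$$

Fix such a group $G$ for this section.

### Blocks

A *block* of a pair $(H,A)$ is a nonempty open interval $B\subset A$ whose $H$-translates are pairwise equal or disjoint. Write $H_B$ for its stabilizer in $H$.

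**Lemma 3.2.** *For every block $B$, the group $H_B|_B$ is finitely generated.*

*Proof.* For each translate $C$ of $B$, let $\varphi_C:B\to C$ be the increasing affine bijection. Form the connected graph whose vertices are the translates, with an edge $C\to Cs$ for each $s$ in a finite generating set of $H$. Label this edge by the homeomorphism $\varphi_Cs\varphi_{Cs}^{-1}$ of $B$. The products of labels along closed paths at $B$ are exactly the elements of $H_B|_B$.

A label is trivial unless $C$ contains a breakpoint of $s$. Since the translates are disjoint, only finitely many edges have nontrivial labels. Collapse each component of the trivially labelled subgraph to a point. This gives a finite connected graph with the same products along closed paths. So $H_B|_B$ is a quotient of its fundamental group. ∎

**Lemma 3.3.** *Let $B\ne A$ be a block of $(H,A)$ which is an orbital of $H_B$. Then some element of $H$ has a breakpoint in $Z=A\setminus BH$.*

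*Proof.* Some end $x$ of $B$ lies in $A$, and hence in $Z$. By Lemma 3.2, some $g\in H_B$ realizes $x$. The orbit $xH$ is infinite, so we can choose $h\in H$ such that $xh$ is not an end of an orbital of $g$. It is an end of an orbital of $g^h$. Therefore $u=g^hg^{-1}$ is not the identity near $xh$.

Since $u\in H'$, it realizes neither end of $A$. Thus $Z\cap\overline{\operatorname{supp}u}$ is a nonempty compact $u$-invariant subset of $A$. Its least point $z$ is fixed by $u$. If $u$ is the identity just to the left of $z$, then $z$ is a breakpoint of $u$, as required.

Otherwise $u$ has an orbital $(z',z)$. By minimality of $z$, this orbital misses $Z$, so it lies in a translate $C=(y,z)$ of $B$. Then $u\in H_C$, and $u$ realizes the right end of the orbital $C$ of $H_C$. By balance it also realizes $y$. Hence $y$ is not an end of $A$, and $y\in Z\cap\overline{\operatorname{supp}u}$. This contradicts the choice of $z$. ∎

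Call a pair $(H,A)$ *wild* if $H|_A$ is wild. Call a wild pair *primitive* if $A^*H=A$ for every wild pair $(H^*,A^*)$ with $H^*\le H$ and $A^*\subset A$.

**Lemma 3.4.** *For every wild pair $(L,C)$ there is a primitive pair $(H,A)$ with $H\le L$ and $A\subset C$.*

*Proof.* We count orbits of breakpoints, an idea from [4]. Let $\beta(H,A)$ be the number of $H$-orbits in $A$ that contain a breakpoint of an element of $H$. By the chain rule, each such orbit contains a breakpoint of a generator, so $\beta(H,A)$ is finite. Among wild pairs with $H\le L$ and $A\subset C$, choose one minimizing $\beta$.

Suppose that $(H^*,A^*)$ witnesses that $(H,A)$ is not primitive. The component $B_0$ of $A^*H$ containing $A^*$ is a block different from $A$, and $H^*\le H_{B_0}$. Let $B\subset B_0$ be the orbital of $H_{B_0}$ containing $A^*$. Then $B$ is a block and $H_B=H_{B_0}$.

By Lemma 3.2, there is a finitely generated $H^\circ\le H_B$ with $H^\circ|_B=H_B|_B$. The pair $(H^\circ,B)$ is wild, because $H^*|_{A^*}$ is a subquotient of $H_B|_B$. Two points of $B$ in the same $H$-orbit lie in the same $H^\circ$-orbit. Lemma 3.3 therefore gives $\beta(H^\circ,B)<\beta(H,A)$, a contradiction. ∎

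### Nesting the germs

**Lemma 3.5.** *Let $C$ be an orbital of $L\le G$. If $r\in L$ is the identity on an open set $U$ with $UL=C$, then $r$ realizes neither end of $C$.*

*Proof.* Suppose that $r$ realizes the left end $a$. Then $r$ has an orbital $(a,b)$, and $b\in C$ because $r$ has fixed points in $C$. Choose $h\in L$ with $b\in Uh$. Then $r^h$ realizes $a$ and is the identity near $b$. So $(a,b)$ is an orbital of $\langle r,r^h\rangle$, and $r^h$ realizes exactly one of its ends. This contradicts balance. The right end is symmetric. ∎

**Proof of Proposition 3.1.** By Lemmas 2.1 and 3.4, $G$ has a primitive pair $(H_0,A_0)$. Given a primitive pair $(H_k,A_k)$, the group $H_k'|_{A_k}$ is wild. By Lemma 2.1 there is a wild pair $(L,C)$ with $L\le H_k'$ and $C\subset A_k$. Applying Lemma 3.4 to it gives a primitive pair $(H_{k+1},A_{k+1})$. By primitivity of $(H_k,A_k)$,
$$H_{k+1}\le H_k',\qquad A_{k+1}\subset A_k,\qquad A_{k+1}H_k=A_k .$$

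We now enlarge these orbitals. Let $\mathcal L_k$ be the family of subgroups $L=\langle H_k,r_1,\dots,r_m\rangle$ of $G$, with $m\ge0$, such that:

- $A_kL$ is an interval, and hence an orbital of $L$;
- each $r_i$ is the identity on an open set $U_i$ with $U_iL=A_kL$.

Call an open set $U$ *$k$-large* if $UL=A_kL$ for some $L\in\mathcal L_k$. The following groups $L^*$ belong to $\mathcal L_k$:

(a) $\langle L_1,L_2\rangle$, where $L_1,L_2\in\mathcal L_k$;

(b) $\langle L,r\rangle$, where $L\in\mathcal L_k$ and $r\in G$ is the identity on an open set $U$ with $UL=A_kL$;

(c) $\langle H_k,L\rangle$, where $L\in\mathcal L_{k+1}$.

To see this, let $D$ be the component of $A_kL^*$ containing $A_k$. In (a), $D$ contains the $L_i$-invariant intervals $A_kL_i$. In (b), it contains $A_kL$, and so contains a point fixed by $r$. In (c), it contains both $A_k$ and $A_{k+1}L$. In each case the generators of $L^*$ preserve $D$, so $A_kL^*=D$. The condition on the sets $U_i$ is inherited; in (c), use $A_{k+1}L^*=A_kL^*$. The same identity shows that $(k+1)$-large sets are $k$-large.

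Let $L\in\mathcal L_k$. By Lemma 3.5, no $r_i$ realizes the left end of $A_kL$. Hence a member of a fixed finite generating set of $H_k$ realizes it. So $\inf A_kL$ takes only finitely many values as $L$ varies. Let $a_k$ be the least of them. Then $H_k\not\le K_k$, and (c) gives $a_k\le a_{k+1}$.

Suppose that $r\in G$ is the identity on a $k$-large set $U$. By (a) and (b), there is $L\in\mathcal L_k$ with $r\in L$, $UL=A_kL$ and $\inf A_kL=a_k$. Lemma 3.5 gives $r\in K_k$.

Every sufficiently short interval $(a_{k+1},a_{k+1}+\varepsilon)$ is $(k+1)$-large, and hence $k$-large. Therefore $K_{k+1}\le K_k$. Every element of $H_{k+1}\le H_k'$ is the identity on an initial subinterval of $A_k$, and such an interval is $k$-large. Therefore $H_{k+1}\le K_k$. ∎

## 4. Nested germs do not occur in $P_n$

**Proposition 4.1.** *A finitely generated subgroup $G\le P_n$ has no sequences $(a_k)$, $(H_k)$ as in the conclusion of Proposition 3.1.*

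Suppose that it does. Fix a finite symmetric generating set $S$ of $G$. Clear denominators by rescaling $[0,1]$ to $[0,q]$, with $q\in\mathbb N$. We may then assume that each $s\in S$ has integer breakpoints and affine pieces $x\mapsto n^jx+b$ with $b\in\mathbb Z$ and $|j|\le c$, for a fixed integer $c\ge1$.

A *standard interval of order* $m\ge0$ is an interval $[in^{-m},(i+1)n^{-m})\subset[0,q)$ with $i\in\mathbb Z$. Each $s\in S$ maps every standard interval of order $m\ge c$ affinely onto a standard interval of order $m-j$, where $n^j$ is its slope there.

### 4.1 The graphs and their inverse limit

Let $\Gamma_k=K_k\backslash G$. By $(*)$ there are $G$-equivariant projections $\Gamma_{k+1}\to\Gamma_k$. Let
$$X=\varprojlim\Gamma_k,$$
with the inverse limit topology of discrete sets. For $\eta\in X$ and $Y\subset X$, write $\eta_k$ and $Y_k$ for their projections to $\Gamma_k$. If $Y$ is compact, every $Y_k$ is finite.

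Make $\Gamma_k$ and $X$ into labelled graphs by joining $v$ to $vs$ for $s\in S$. Each $\Gamma_k$ is connected, and the components of $X$ are the $G$-orbits. From now on, "connected" refers to these graphs.

Write $d$ for graph distance and $N_r$ for the closed $r$-neighbourhood. Projections do not increase distances, and $N_r(Y)$ is compact if $Y$ is. A set is *$r$-connected* if any two of its points are joined by a sequence in the set with steps of length at most $r$. A set *separates* two vertices outside it if it meets every path between them.

A vertex $v=K_kg$ has *position* $a_kg$. Let $I_m(v)$ be the standard interval of order $m$ containing this position. For $\eta\in X$, the positions of the $\eta_k$ are nondecreasing in $k$. So $I_m(\eta_k)$ is eventually constant in $k$, and we call its eventual value $I_m(\eta)$.

Let $v$ be a vertex of $\Gamma_k$ or of $X$, and let $g,g'\in G$. For all large $m$, the element $g$ maps $I_m(v)$ affinely onto $I_{m-j}(vg)$, with slope $n^j$ independent of $m$. Moreover,
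$$vg=vg'\iff g\text{ and }g'\text{ agree on }I_m(v)\text{ for large }m. \tag{1}$$
For $\Gamma_k$, this follows from the definition of $K_k$. For $X$, it follows because $\eta g=\eta g'$ exactly when $\eta_kg=\eta_kg'$ for all large $k$.

We can therefore define the *height* $h_v(vg)=j$. Heights of adjacent vertices differ by at most $c$. Changing $v$ within its orbit changes $h_v$ by a constant.

### 4.2 Valleys and rims

For an integer $t\ge0$, the *valley* $V_t(v)$ is the component of $\{w\in vG:h_v(w)\le t\}$ containing $v$. Its *rim* is
$$R_t(v)=\{w\in V_t(v):h_v(w)\ge t-c\}.$$
Two properties are immediate.

**(V1)** The valley $V_t(v)$ contains $N_{t/c}(v)$. If $w\in V_t(v)$ and $t'=t-h_v(w)$, then $V_t(v)=V_{t'}(w)$ and $R_t(v)=R_{t'}(w)$.

**(V2)** A vertex of $V_t(v)$ adjacent to a vertex outside $V_t(v)$ lies in $R_t(v)\cap R_{t+1}(v)$.

Part (i) of the next lemma is a form of the tree-likeness of action graphs of subgroups of Thompson's group $V$. Hyde, Skipper and Zaremsky [8] prove that tree-likeness with a similar height function.

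**Lemma 4.2.**

(i) *There is an integer $\delta\ge1$ such that every rim, in $X$ or in any $\Gamma_k$, has diameter at most $\delta$.*

(ii) *Given $\eta\in X$ and $t\ge0$, for all large $k$ the projection $V_t(\eta)\to V_t(\eta_k)$ is an isomorphism of graphs preserving heights.*

*Proof.* Suppose that a word $g$ labels a path from $v$ inside $V_t(v)$. By induction on its length, $g$ maps $I_{t+c}(v)$ affinely onto a standard interval of order $t+c-h_v(vg)\ge c$.

Consequently, $t$ and $I_{t+c}(v)$ determine which words label such paths, the heights of their endpoints and, by (1), which endpoints coincide. This proves (ii).

If $w,w'$ lie in one rim, then $w'\in V_c(w)$ and $h_w(w')\ge-c$. So $w'=wg$, where $g$ maps $I_{2c}(w)$ affinely onto a standard interval of order at most $3c$. There are finitely many affine maps between standard intervals of these orders. For each one that is a restriction of an element of $G$, choose such an element. By (1), any $\delta$ bounding the word lengths of the chosen elements will do. ∎

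**Lemma 4.3.** *Let $V\subset\Gamma_k$ be a valley with rim $R$. Let $\tau$ be a $4\delta$-connected set with $d(\tau,R)>5\delta$. Then $\tau\cap V=\emptyset$ or $\tau\subset V$. In the second case, any two vertices of $R\cup(\Gamma_k\setminus V)$ are joined by a path missing $\tau$.*

*Proof.* By (V2), a path of length at most $4\delta$ starting in $\tau\cap V$ cannot leave $V$. This gives the dichotomy.

Suppose that $\tau\subset V$. From a vertex outside $V$, follow a path until it first meets $V$. This path ends in $R$ and misses $\tau$. Any two vertices of $R$ are joined by a path of length at most $\delta$, which also misses $\tau$. ∎

The next lemma is a version of the familiar coarse connectedness of minimal cutsets; compare [13].

**Lemma 4.4.** *If $W\subset\Gamma_k$ separates $u$ from $v$, then so does some $4\delta$-connected subset of $W$.*

*Proof.* Let $A$ be the component of $u$ in $\Gamma_k\setminus W$, and let $B$ be the component of $v$ in $\Gamma_k\setminus A$. Let $\tau$ consist of the vertices of $B$ adjacent to $A$. Then $\tau\subset W$, and every path from $A$ to $B$ meets $\tau$.

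Take $y,y'\in\tau$. Let $t\ge0$ be least with $y'\in V_t(y)$, and put $t'=t-h_y(y')$. Consider the rims
$$R_0(y),\ R_1(y),\ \dots,\ R_t(y)=R_{t'}(y'),\ \dots,\ R_1(y'),\ R_0(y').$$
The first contains $y$ and the last contains $y'$. A path between $y$ and $y'$ cannot stay in $V_i(y)$ for $i<t$, or in $V_i(y')$ for $i<t'$. By (V2), consecutive rims in the list intersect, and every such path meets all of them.

There is a path from $y$ to $y'$ inside $B$, and another whose interior lies in $A$. So each listed rim contains a point of $B$ and a point of $A\cup\{y,y'\}$. A geodesic between these two points meets $\tau$. Thus each listed rim is within $\delta$ of a point of $\tau$. These points join $y$ to $y'$ with steps of length at most $4\delta$. ∎

### 4.3 A minimal set

Call a nonempty compact set $M\subset X$ *absorbing* if
$$\emptyset\ne R_t(\eta)\subset M\qquad\text{for all }\eta\in M\text{ and }t\ge c\delta.$$
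A nonempty intersection of absorbing sets is absorbing.

**Lemma 4.5.** *Let $E_k\subset\Gamma_k$ be nonempty finite connected sets of unbounded cardinality, with $E_{k+1}$ projecting into $E_k$. Put $Y=\varprojlim E_k$. Then $N_\delta(Y)$ is absorbing.*

*Proof.* The set $Y$ is nonempty and compact. We first show that $Y$ meets $R_t(\eta)$ for every $\eta\in Y$ and $t\ge0$.

Choose $l$ such that Lemma 4.2(ii) holds for all $k\ge l$. For these $k$, the valley $V_t(\eta_k)$ injects into $\Gamma_l$. So if $|E_k|>|E_l|$, the set $E_k$ is not contained in $V_t(\eta_k)$. Since $E_k$ is connected and contains $\eta_k$, it then meets $R_t(\eta_k)$.

Hence, for infinitely many $k$, some $\zeta\in R_t(\eta)$ satisfies $\zeta_k\in E_k$. Such a $\zeta$ is determined by $\zeta_l\in E_l$, so a single $\zeta$ works for infinitely many $k$. This $\zeta$ lies in $Y$.

Now let $\xi\in N_\delta(Y)$ and $t\ge c\delta$. By (V1), $R_t(\xi)$ is a rim of a point of $Y$. It therefore meets $Y$, and by Lemma 4.2(i) it lies in $N_\delta(Y)$. ∎

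**Lemma 4.6.** *There is a minimal absorbing set.*

*Proof.* Recursively choose finite sets $\mathcal W_k$ of words in $S$ such that $\mathcal W_k$ generates $H_{k+1}$ as a monoid and each word in $\mathcal W_{k+1}$ is a concatenation of words in $\mathcal W_k$.

Since $H_{k+1}\le K_k$, the words in $\mathcal W_k$ label closed paths at the base vertex $K_k$ of $\Gamma_k$. Let $E_k$ be the set of vertices on these paths. It is finite and connected, and $E_{k+1}$ projects into $E_k$.

Suppose that the cardinalities $|E_k|$ are bounded. Then for some $k<l$, the based labelled graphs induced on $E_k$ and $E_l$ are isomorphic. So the words in $\mathcal W_k$ label closed paths at the base vertex of $\Gamma_l$. This gives $H_{k+1}\le K_l\le K_{k+1}$, contrary to $(*)$.

Lemma 4.5 therefore gives an absorbing set. Compactness and Zorn's lemma give a minimal one. ∎

Fix a minimal absorbing set $M$. Let $\eta\in X$ be at finite distance from $M$. By (V1), for all large $t$ the rim $R_t(\eta)$ is a nonempty subset of $M$. Thus $h_\eta$ is unbounded above, and (V2) gives $R_t(\eta)\cap R_{t+1}(\eta)\neq\emptyset$ for all $t\ge0$. It follows that for every $t_0\ge0$, the set
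$$P(\eta,t_0)=N_\delta\Bigl(\bigcup_{t\ge t_0}R_t(\eta)\Bigr)$$
is infinite, connected, and contained in $N_r(M)$ for some $r$.

**Lemma 4.7 (recurrence).** *Let $\eta$ be at finite distance from $M$, and let $u\in M_k$. There are arbitrarily large $t$ such that $R_t(\eta)_k\subset N_{3\delta}(u)$.*

*Proof.* Fix $t_0$ and put $P=P(\eta,t_0)$. Its projections $P_j$ are finite and connected. Their cardinalities are unbounded because $P$ is infinite. Put $Y=\varprojlim P_j$.

By Lemma 4.5, $N_\delta(Y)$ is absorbing. It meets $M$, so minimality gives $M\subset N_\delta(Y)$. Hence $u$ is within $2\delta$ of $R_t(\eta)_k$ for some $t\ge t_0$. This set has diameter at most $\delta$. ∎

### 4.4 Barriers

Fix $o\in M$ and put $P=P(o,0)$. Choose $r$ such that the compact set $Q=N_r(M)$ contains $P$.

A *barrier of width $w$* in $\Gamma_k$ is a $4\delta$-connected set $\tau$ that separates $o_k$ from some vertex $v\in(P\cap M)_k$, where
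$$d(o_k,\tau)>w\qquad\text{and}\qquad d(v,\tau)>w.$$
Since $P_k$ is connected and contains $o_k$ and $v$, every barrier meets $Q_k$.

Barriers of any width $w$ exist. Choose $t>c+cw$, and then $t'>t+c+cw$ with $t'\ge c\delta$. For large $k$, take $\tau=R_t(o_k)$ and $v\in R_{t'}(o_k)$. Lemma 4.2(ii) gives $v\in(P\cap M)_k$, property (V2) gives separation, and the differences in height give the distance bounds.

**Lemma 4.8.** *Let $\tau\subset\Gamma_k$ be a barrier of width $8\delta$. For every $w$, there are $l>k$ and a barrier $\tau'\subset\Gamma_l$ of width $w$ that projects into $\tau$.*

*Proof.* Let $v$ be the vertex in the definition of the barrier $\tau$. By Lemma 4.7, choose $t>cw$ and then $t'>t+c$ such that
$$R_t(o)_k\subset N_{3\delta}(o_k),\qquad R_{t'}(o)_k\subset N_{3\delta}(v).$$
Choose $t''>t'+c+cw$ with $t''\ge c\delta$. Take $l>k$ so large that Lemma 4.2(ii) applies to $V_{t''}(o)$. In $\Gamma_l$, write
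$$V=V_t(o_l),\quad R=R_t(o_l),\quad V'=V_{t'}(o_l),\quad R'=R_{t'}(o_l).$$
Pick $y\in R$, $y'\in R'$ and $v'\in R_{t''}(o_l)$. Then $v'\in(P\cap M)_l$. Comparing heights shows that $y'\notin V$ and $v'\notin V'$.

Let $W\subset\Gamma_l$ be the preimage of $\tau$. The balls $N_{3\delta}(o_k)$ and $N_{3\delta}(v)$ are connected and lie at distance more than $5\delta$ from $\tau$. Hence $W$ separates $y$ from $y'$, and $d(W,R\cup R')>5\delta$. By Lemma 4.4, some $4\delta$-connected set $\tau'\subset W$ separates $y$ from $y'$.

We apply Lemma 4.3 to both valleys. The connected set $V'$ contains $y$ and $y'$, so it meets $\tau'$. Hence $\tau'\subset V'$. On the other hand, $y\in R$ and $y'\notin V$, so $\tau'$ cannot be contained in $V$. Hence $\tau'\cap V=\emptyset$.

Thus $o_l$ is joined to $y$ by a path in $V$, which misses $\tau'$. By Lemma 4.3, $y'$ is joined to $v'$ by a path missing $\tau'$. So $\tau'$ separates $o_l$ from $v'$.

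Finally, $N_w(o_l)\subset V$ gives $d(o_l,\tau')>w$. Heights on $\tau'$ are at most $t'$, while $v'$ has height greater than $t'+cw$. So $d(v',\tau')>w$. ∎

**Proof of Proposition 4.1.** By Lemma 4.8, there are indices $k_0<k_1<\cdots$ and barriers $\tau_i\subset\Gamma_{k_i}$ of widths $w_i\ge8\delta$, such that $w_i\to\infty$ and $\tau_{i+1}$ projects into $\tau_i$. Each $\tau_i$ meets $Q_{k_i}$. By compactness, there is $\eta\in Q$ with $\eta_{k_i}\in\tau_i$ for every $i$.

By Lemma 4.7, fix $t$ with $R_t(\eta)_{k_0}\subset N_{3\delta}(o_{k_0})$. Choose $l$ such that $V_t(\eta)\to V_t(\eta_k)$ is an isomorphism preserving heights for every $k\ge l$.

Let $k_i\ge l$. Projecting to $\Gamma_{k_0}$ shows that $d(\tau_i,R_t(\eta_{k_i}))>5\delta$. Since $\eta_{k_i}\in\tau_i$, Lemma 4.3 gives $\tau_i\subset V_t(\eta_{k_i})$. The same lemma shows that $\tau_i$ cannot separate two vertices outside this valley. So the valley contains one of the two vertices in the definition of the barrier $\tau_i$. Call this vertex $u_i$. Then
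$$u_i\in M_{k_i},\qquad d(\eta_{k_i},u_i)>w_i.$$

Let $\zeta^i\in V_t(\eta)$ be the point projecting to $u_i$. Then $d(\eta,\zeta^i)>w_i$, so the points $\zeta^i$ take infinitely many values. But their projections to $\Gamma_l$ all lie in the finite set $M_l$, and $V_t(\eta)$ injects into $\Gamma_l$. This is a contradiction. ∎

## 5. Proofs of Theorem A and Corollary C

**Proof of Theorem A.** Suppose that $G\le P_n$ is balanced and $\operatorname{dp}(G)=\infty$. By Theorem B and Lemma 2.1, $G$ has a finitely generated wild subgroup. This subgroup is balanced, so Propositions 3.1 and 4.1 give a contradiction. This proves (1)⇒(2).

Theorem B and Lemma 2.1 give (2)⇒(3). Elementary amenability passes to subgroups and fails for $F$ [7], so (3)⇒(4). Brin's Ubiquity Theorem [5] is (4)⇒(1). ∎

**Proof of Corollary C.** (1) Since $F$ is non-amenable [9, 11], an amenable group contains no copy of $F$. Apply Theorem A.

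(2) Let $G\le T$ contain neither $F$ nor a non-abelian free group. By Margulis's theorem [10], a group of circle homeomorphisms with no non-abelian free subgroup preserves a probability measure. Rotation number is then a homomorphism on $G$, and its kernel fixes the support of the measure pointwise. So $G'$ fixes a point $x$.

Let $H\le G'$ be finitely generated. If $x$ is irrational, each generator of $H$ is the identity near $x$, because its affine pieces have rational coefficients. So $H$ fixes a rational point whether or not $x$ is rational. Cutting the circle there embeds $H$ in $P_2$. By Theorem A, $H$ is elementary amenable. Hence so are $G'$ and $G$. ∎
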